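\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SU}{\mathrm{SU}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\title[Dual tori and rationality]{Dual tori, compactified Jacobians and the failure of derived invariance of rationality}
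\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the duality between two torus fibrations attached to a net of genus two curves on a rational surface. It yields a derived equivalence between a rational smooth complex projective fourfold and one which is not stably rational. Hence rationality is not a derived invariant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$, and $D(V)$ will denote the bounded derived category of coherent sheaves on $V$. Two smooth projective varieties are \emph{derived equivalent} if there is a $\C$-linear exact equivalence between these categories. We will examine whether a variety which is derived equivalent to a rational variety must itself be rational. This is a basic question for the categorical approach to rationality problems, which is surveyed in \cite{AuB,Kuz}.

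There is a good deal of evidence for a positive answer. For surfaces it follows from Castelnuovo's criterion, since the plurigenera and the irregularity are derived invariants \cite{Huy,PS}. If $-K_V$ is big then every variety derived equivalent to $V$ is birational to $V$, by Kawamata's extension \cite{Kaw} of the Bondal--Orlov theorem. For simply connected threefolds the Artin--Mumford obstruction \cite{AM}, the torsion in $H^3(V,\Z)$, is the torsion in the topological $K$-group $K^1(V)$ and so is a derived invariant, cf.\ \cite{Add}. Some birational invariants are known to change under derived equivalence, among them the fundamental group \cite{Sch} and the Brauer group \cite{Add}, but those examples have trivial canonical bundle and are far from rational. To our knowledge the question has remained open in every dimension greater than two, as has its analogue for stable rationality.

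Niblo, Plymen and Wright \cite{NPW} show that the Poincar\'e bundle gives a duality in $K$-theory, equivariant for the Weyl group, between the maximal tori of Langlands dual groups. It does so even when the two actions are visibly different: for $\SU_3$ one torus has three fixed points and the other has one. An equivariant duality of tori can therefore conceal a geometric difference. This idea underlies Theorem \ref{picard} below, and Theorem \ref{main} shows a similar phenomenon in which the concealed difference is rationality.

For this we use the holomorphic form of the duality, which is due to Mukai \cite{Muk}, and we apply it to a family of curves $C$ of genus two, with its monodromy action. The two tori are $\Pic^2(C)$ and $\Pic^3(C)$. In our family the first has a fixed point, the canonical class, and the second has none. Their product nevertheless carries a canonical Poincar\'e bundle, so the duality survives when $C$ moves.

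\begin{theorem}\label{main}
Let $B$ be a general net of plane quartics singular at a given point. Let $X$ and $Y$ be the compactified Jacobians of degrees $2$ and $3$ of the resulting family of genus two curves, as in Definition \ref{XY}. Then $X$ and $Y$ are smooth projective fourfolds with the following properties.
\begin{itemize}
\item[(a)] There is an equivalence $D(X)\simeq D(Y)$.
\item[(b)] The variety $X$ is rational.
\item[(c)] The variety $Y$ is unirational and $\Br(Y)$ contains an element of order two. In particular $Y$ is not stably rational.
\end{itemize}
\end{theorem}

Recall that two varieties are \emph{$L$-equivalent} if the difference of their classes in the Grothendieck ring of varieties is killed by a power of the class $\LL$ of the affine line.

\begin{corollary}\label{cor}
Let $n\geq4$. Among smooth projective unirational varieties of dimension $n$, none of the following is a derived invariant: rationality, stable rationality, retract rationality, universal triviality of $CH_0$, the Brauer group, the $L$-equivalence class.
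\end{corollary}

The last item concerns a conjecture of Kuznetsov and Shinder \cite{KS}, to which hyperk\"ahler counterexamples were found by Meinsma \cite{Mei}. We do not decide whether rationality is a derived invariant of threefolds.

The duality already has a consequence when the symmetry group is a Weyl group. Popa and Schnell \cite{PS} proved that derived equivalent varieties have isogenous Picard varieties. They conjectured that these Picard varieties are derived equivalent, and Pham \cite{Pham} confirmed this for surfaces.

\begin{theorem}\label{picard}
Any two isogenous abelian varieties occur as the Picard varieties of a pair of derived equivalent smooth projective varieties. There are derived equivalent threefolds whose Picard varieties are not derived equivalent.
\end{theorem}

Several ingredients of Theorem \ref{main} come from elsewhere. Arinkin \cite{Ar} extended the Poincar\'e bundle over integral curves with planar singularities, and Melo, Rapagnetta and Viviani \cite{MRV} treated reduced curves. Equivalences between Jacobians of different degrees were constructed for curves on K3 surfaces by Sawon \cite{Saw} and by Addington, Donovan and Meachan \cite{ADM}. The closest precedent is \cite{AAFH}, where the equivalence between degrees $0$ and $g-1$ is used to show that the existence of a rational point is not a derived invariant. Our Brauer class is the obstruction to a universal bundle studied by Mestrano and Ramanan \cite{MR}. What is new is a complete family for which both Jacobians are smooth, this obstruction is non-zero on one of them, and the other is rational.

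We start in Section \ref{example} with the model case of the Weyl group of $\SU_n$, and prove Theorem \ref{picard}. Section \ref{jacobians} introduces the net and the varieties $X$ and $Y$. The duality between them is established in Section \ref{duality}, which is the core of the paper. In Section \ref{brauer} we produce the Brauer class on $Y$, and in Section \ref{end} we deduce Theorem \ref{main} and Corollary \ref{cor}.

\section{The example of $\SU_n$: Picard varieties}\label{example}

This section shows, in a setting without singular fibres, how the duality alters integral cohomology in low degree. The later sections are logically independent of it.

Let a finite group $W$ act on an abelian variety $A$ by group automorphisms, and give the dual variety $A^\vee$ the dual action. Let $Z$ be a smooth projective variety on which $W$ acts freely, and put
$$V=(A\times Z)/W,\qquad V^\vee=(A^\vee\times Z)/W.$$
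These are dual abelian schemes over $Z/W$, so the Poincar\'e bundle induces an equivalence $D(V)\simeq D(V^\vee)$ by \cite{Muk}. A construction of this kind was used by Petrov, in the appendix to \cite{AB}, to vary Hodge numbers in positive characteristic.

The zero section splits $\Pic^0(V)$ as $\Pic^0(Z/W)\times G$, where $G$ consists of the bundles trivial on that section. Restriction to a fibre maps the connected group $G$ to the identity component $((A^\vee)^W)^0$ of the fixed subgroup. A bundle in the kernel is trivial on every fibre, as one sees on $A\times Z$, so it comes from $Z/W$ and is trivial. Both groups have dimension $\dim H^1(A,\cO)^W$, so the map is an isomorphism. The same applies to $V^\vee$, and therefore
\begin{equation}\label{pic}
\begin{aligned}
\Pic^0(V)&\cong\Pic^0(Z/W)\times((A^\vee)^W)^0,\\
\Pic^0(V^\vee)&\cong\Pic^0(Z/W)\times(A^W)^0.
\end{aligned}
\end{equation}

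Now let $P$ be an abelian variety and let $N$ be a subgroup killed by an integer $n\geq2$. The analogue of the maximal torus of $\SU_n$ is
$$T=\{(a_1,\dots,a_n)\in P^n: a_1+\dots+a_n=0\},$$
with $W=S_n$ permuting the coordinates. Let $W$ act trivially on $P$ and set $A=(P\times T)/N$, where $\nu\in N$ is embedded as $(\nu,(\nu,\dots,\nu))$. Since $T^W$ is finite and $N$ meets $P\times0$ trivially, we have $(A^W)^0\cong P$. The quotient of $A$ by the image of $T$ is $P/N$. Its dual is a $W$-fixed abelian subvariety of $A^\vee$ of dimension $\dim P$, so $((A^\vee)^W)^0\cong(P/N)^\vee$.

\begin{proof}[Proof of Theorem \ref{picard}]
Given $P'$ isogenous to $P$, choose $N$ with $(P/N)^\vee\cong P'$. By \cite{Ser} there is a smooth complete intersection surface $Z$ with a free action of $S_n$. Then $\Pic^0(Z/W)=0$, and (\ref{pic}) gives the first statement.

For the second let $P=E$ be an elliptic curve without complex multiplication, and take $n=|N|=2$. Let $Z$ be an elliptic curve not isogenous to $E$, with $W$ acting by a translation, and write $J=Z/W$ and $E'=E/N$. The threefolds $V,V^\vee$ have Picard varieties $J\times E'$ and $J\times E$. By \cite{Orl} the product of an abelian variety with its dual is a derived invariant. A derived equivalence between these two surfaces would thus give $J^2\times E'^2\cong J^2\times E^2$, and hence $E'^2\cong E^2$. Since $\mathrm{End}(E)=\Z$, every elliptic curve in $E^2$ is isomorphic to $E$, while $E'$ is not. This is a contradiction.
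\end{proof}

The varieties in this example are not simply connected. To reach a rational total space we must let the tori degenerate.

\section{Curves on the cubic scroll and their Jacobians}\label{jacobians}

\subsection{The net}
Let $S$ be the blow-up of $\PP^2$ at a point. Write $e$ for the exceptional curve and $f$ for the class of a fibre of the ruling $S\to\PP^1$. The class $h=e+2f$ embeds $S$ as a cubic scroll, and the quartics singular at the given point form the linear system $|H|$, where
$$H=2h=2e+4f.$$
The class $-K_S=2e+3f$ is very ample and $K_S+H=f$, so the members of $|H|$ have arithmetic genus two. We have $H^2=12$ and
$$\dim|H|=11,\qquad \dim|-K_S|=8,\qquad \dim|e+jf|=2j\quad(j\geq0).$$

\begin{definition}
A member of $|H|$ is \emph{special} if it has the form $F\cup R$, where $F\in|f|$ and $R\in|-K_S|$ is a smooth curve meeting $F$ transversally.
\end{definition}

On a special curve $F$ is rational, $R$ has genus one, and there are two nodes $p_1,p_2$. The degrees of the components are $h\cdot F=1$ and $h\cdot R=5$.

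Fix a general net $B\cong\PP^2$ in $|H|$. We denote the universal curve by $q:\cC\to B$ and its fibres by $C_b$. Let $B^{\rm sm}\subset B^{\rm int}$ be the open sets over which the fibres are smooth, respectively integral.

\begin{lemma}\label{net}
The net has the following properties.
\begin{itemize}
\item[(a)] The set $B\setminus B^{\rm int}$ is finite and the curves over it are special.
\item[(b)] Suppose that $C_b$ is special, and write the family near $p_i$ as $xy=t_i$, with $t_i$ a function on $B$. Then $t_1,t_2$ are local coordinates at $b$.
\item[(c)] The variety $\cC$ is smooth, and every line bundle on it has even degree on the fibres of $q$.
\item[(d)] The representation of $\pi_1(B^{\rm sm})$ on $H^1(C_b,\C)$ is irreducible.
\end{itemize}
\end{lemma}

\begin{proof}
Since $H\cdot f=2$, a non-integral member of $|H|$ either contains a fibre of the ruling or is a sum of two sections. The sums of two sections form families of dimension $2j+2(4-j)=8$. The members containing a fibre form an irreducible family of dimension $1+8=9$, whose general element is special. A general plane in $\PP^{11}$ misses any given subvariety of dimension at most $8$, and meets the locus of special curves transversally in finitely many points. This proves (a).

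Regard $t_1,t_2$ as functions on $|H|$ near $b$. Up to a non-zero constant, the differential of $t_i$ is evaluation of sections at $p_i$. As $H$ is very ample these two differentials are independent. Both functions vanish on the locus of special curves, which has codimension two, so their differentials span its conormal space. Transversality now gives (b).

The net has no base points, so $\cC\subset S\times B$ is a $\PP^1$-bundle over $S$, and $\Pic(\cC)$ is generated by $\Pic(S)$ and $\cO_B(1)$. The latter has degree zero on $C_b$, and a class $d$ on $S$ has degree $d\cdot H=2\,d\cdot h$. This gives (c).

Finally $B$ contains a Lefschetz pencil, and all of $H^1(C_b,\C)$ is vanishing cohomology because $H^1(S,\C)=0$. Thus (d) is the absolute irreducibility of the monodromy on vanishing cohomology \cite[\S5]{Del}.
\end{proof}

\subsection{The moduli spaces}
The slope of a pure one-dimensional sheaf $I$ on $S$ is $\chi(I)/(h\cdot c_1(I))$. For $\chi=1,2$ let $\mathbf M_\chi$ be Simpson's projective moduli space of semistable sheaves of this kind with $c_1=H$ and Euler characteristic $\chi$, see \cite{HL}. The Fitting support defines a morphism $\mathbf M_\chi\to|H|$.

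\begin{definition}\label{XY}
We set $X=\mathbf M_1\times_{|H|}B$ and $Y=\mathbf M_2\times_{|H|}B$.
\end{definition}

All the curves $C_b$ are reduced. Thus $X$ and $Y$ are the relative moduli spaces of semistable torsion-free sheaves of rank one on the fibres of $q$. The degree of such a sheaf is $\chi+1$. On an integral curve every such sheaf is stable.

On a special curve let $I^F$ and $I^R$ be the largest subsheaves of $I$ supported on $F$ and on $R$. Semistability means that $\chi(I^F)\leq\chi/6$ and $\chi(I^R)\leq5\chi/6$. Neither bound is an integer, so stability and semistability are both equivalent to
\begin{equation}\label{stable}
\chi(I^F)\leq0,\qquad\chi(I^R)\leq\chi-1.
\end{equation}
If $I$ is invertible at exactly $k$ of the two nodes then $\chi(I^F)+\chi(I^R)=\chi-k$. Hence a stable sheaf fails to be invertible at no more than one node. If $I$ is invertible then $\chi(I^F)=\deg(I|_F)-1$, so $I$ is stable precisely when $\deg(I|_F)$ is $0$ or $1$.

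Since all the sheaves concerned are stable, universal sheaves exist \'etale locally on $X$ and $Y$, and their only automorphisms are scalars.

\begin{proposition}\label{smooth}
Let $V$ be $X$ or $Y$, with projection $\pi:V\to B$.
\begin{itemize}
\item[(a)] $V$ is a smooth irreducible projective fourfold and $\pi$ is flat.
\item[(b)] Let $C_b$ be special and let $I\in V_b$ be non-invertible at $p_i$. Then near $I$ the variety $V$ is analytically isomorphic over $B$ to
$$\{(b',u,v,z)\in B\times\C^3: uv=t_i(b')\}$$
near $(b,0,0,0)$, and the non-invertible sheaves are given by $u=v=0$.
\item[(c)] Each fibre $V_b$ is a reduced surface in which the invertible sheaves are dense. It is irreducible if $C_b$ is integral. If $C_b$ is special it has two components, distinguished by $\deg(I|_F)$.
\item[(d)] The canonical bundle of $V$ is pulled back from $B$.
\end{itemize}
\end{proposition}

\begin{proof}
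Let $I$ be any stable sheaf in $\mathbf M_\chi$. The image of a non-zero map $I\to I\otimes K_S$ would have slope at least that of $I$. Twisting it by the ample class $-K_S$ would then give a destabilising subsheaf of $I$. Hence $\Ext^2_S(I,I)=0$ by Serre duality, and the stable locus of $\mathbf M_\chi$ is smooth of dimension $H^2+1=13$. The projective scheme $V$ lies in this locus and is the preimage of a general linear space of codimension $9$. By the Kleiman--Bertini theorem it is smooth of pure dimension $4$.

For (b) we use the deformation theory of sheaves on nodal curves \cite[\S3]{CKV}. The map from deformations of $I$ to deformations of its stalk at $p_i$ is formally smooth. The pair consisting of a node and its non-free module of rank one has miniversal deformation space with coordinates $u,v$. The module remains non-free only at the origin, and the node is smoothed by the parameter $uv$. So $V$ is locally smooth over the threefold $\{uv=t_i\}\subset B\times\C^2$, necessarily of relative dimension one.

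For integral curves (c) is the theorem of \cite{AIK}. For special curves it follows from (b), since the line bundles of a given bidegree form a torsor under a connected group of dimension two. Thus $\pi$ is an equidimensional map between smooth schemes and is flat. Its generic fibre is irreducible, hence so is $V$. This completes (a).

On the locus of invertible sheaves $\pi$ is smooth, with relative tangent bundle $\pi^*R^1q_*\cO_\cC$. The complement of this locus lies over the curve $B\setminus B^{\rm sm}$ and has fibres of dimension at most one. It therefore has codimension at least two, and (d) follows.
\end{proof}

\section{Duality between $X$ and $Y$}\label{duality}

We first construct a kernel and check that it is compatible with the symmetries. We then show that its composite with the adjoint kernel is concentrated on the diagonal.

\subsection{Construction of the kernel}
Let $\Omega=X\times_BY$. By Proposition \ref{smooth} this is an irreducible local complete intersection of dimension $6$. Let $j:U\to\Omega$ be the inclusion of the open set of pairs $(I,M)$ in which at least one sheaf is invertible. At each of its points $U$ is smooth over $X$ or over $Y$, so $U$ is smooth. The complement of $U$ has dimension at most $3$, and in particular $\Omega$ is normal.

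For a flat family $\cF$ of sheaves on the fibres of $q$ let $\lambda(\cF)=\det Rq_*\cF$ be the determinant of cohomology. It commutes with base change, and multiplication of $\cF$ by a unit $c$ on the base acts on $\lambda(\cF)$ by $c^{\chi(\cF)}$.

Choose local universal sheaves $\cI$ for $X$ and $\cM$ for $Y$, and let $\omega$ be the relative dualising sheaf of $q$. Over $U$ the sheaf $\cI\otimes\cM\otimes\omega^{-2}$ is a flat family of degree $2+3-4=1$, so its Euler characteristic is zero. The local universal sheaves are identified on overlaps up to scalars, and we have just seen that scalars act trivially on
$$\lambda(\cI\otimes\cM\otimes\omega^{-2}).$$
These line bundles therefore descend to a line bundle on $U$, whether or not a global universal sheaf exists.

\begin{definition}
The \emph{Poincar\'e sheaf} is the reflexive sheaf of rank one on $\Omega$ given by $\cP=j_*\lambda(\cI\otimes\cM\otimes\omega^{-2})$. For $x\in X_b$ we write $\cP_x$ for its restriction to $\{x\}\times Y_b$, and also for the extension of this sheaf by zero to $Y$.
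\end{definition}

\subsection{The integral fibres}
Over $B^{\rm int}$ we will use Theorems A and C of \cite{Ar}. For their formulation in families see also \cite{ADM,MSY}.

\begin{theorem}[Arinkin]\label{arinkin}
Consider a flat projective family of integral curves with planar singularities over a smooth variety $T$, with a section through its smooth locus. Let $\bar J\to T$ be the moduli space of torsion-free sheaves of rank one and degree zero. Let $\cI_0,\cM_0$ be the universal sheaves for the two factors of $\bar J\times_T\bar J$, normalised along the section. Then the line bundle
$$\lambda(\cI_0\otimes\cM_0)\otimes\lambda(\cI_0)^{-1}\otimes\lambda(\cM_0)^{-1}\otimes\lambda(\cO),$$
defined where one of the two sheaves is invertible, extends to a coherent sheaf on $\bar J\times_T\bar J$ which is flat over each factor with maximal Cohen--Macaulay fibres. For each $t\in T$ the restriction of this sheaf to $\bar J_t\times\bar J_t$ is the kernel of an autoequivalence of $D(\bar J_t)$.
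\end{theorem}

\begin{lemma}\label{integral}
The sheaf $\cP$ is Cohen--Macaulay over $B^{\rm int}$. If $b\in B^{\rm int}$ and $x,x'$ are distinct points of $X_b$, then $\Hom(\cP_x,\cP_x)=\C$ and $\Ext^*_Y(\cP_x,\cP_{x'})=0$.
\end{lemma}

\begin{proof}
Pass to an \'etale neighbourhood $T$ of $b$ over which $q$ has a section $s$ through its smooth locus. Identify $\bar J$ with $X_T$ and with $Y_T$ by putting $\cI=\cI_0(2s)$ and $\cM=\cM_0\otimes\omega^2(-s)$. Then over $U$ we have
$$\cP\cong\lambda(\cI_0\otimes\cM_0(s))\cong\lambda(\cI_0\otimes\cM_0)\otimes s^*\cO(s).$$
This differs from the bundle in Theorem \ref{arinkin} by line bundles pulled back from the factors. Arinkin's extension is maximal Cohen--Macaulay, hence reflexive, so up to the same twist it agrees with $\cP$ on all of $\Omega_T$. This proves the first claim.

It also shows that there is an equivalence $D(X_b)\to D(Y_b)$ taking each skyscraper sheaf $\cO_x$ to $\cP_x$. Hence $\Hom(\cP_x,\cP_x)=\C$ and $\Ext^*_{Y_b}(\cP_x,\cP_{x'})=0$. The inclusion $i:Y_b\to Y$ is cut out near its image by a regular sequence of two functions, so the cohomology sheaves of $Li^*i_*\cP_x$ are $\cP_x\otimes\Lambda^k\C^2$ for $k=0,1,2$. The vanishing of $\Ext^*_Y$ now follows by adjunction.
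\end{proof}

\subsection{The special fibres}

\begin{proposition}\label{CM}
The sheaf $\cP$ is Cohen--Macaulay on all of $\Omega$. It is flat over $X$, and each $\cP_x$ is a maximal Cohen--Macaulay sheaf on the corresponding fibre of $Y$.
\end{proposition}

\begin{proof}
For the first statement it remains to consider a point $(I,M)$ over a special curve $C_b$, where neither sheaf is invertible. We use Lemma \ref{net}(b) and Proposition \ref{smooth}(b).

If $I$ and $M$ are non-invertible at different nodes then $\Omega$ is given locally by $uv=t_1$, $u'v'=t_2$ in $B\times\C^6$. This is smooth, so the reflexive sheaf $\cP$ is invertible there.

Suppose instead that both are non-invertible at the same node, say $p_1$. Then $(I,M)$ has an analytic neighbourhood $\Gamma\times\DD$, where $\Gamma$ is the intersection of the cone $\{uv=u'v'\}$ with a ball, and $\DD$ is a polydisc with coordinates $z,z',t_2$. Let $\nu:\widetilde\Gamma\to\Gamma$ be a small resolution. Since $\Gamma$ and $\DD$ are Stein and $\Gamma$ has a rational singularity, the structure sheaves of $\widetilde\Gamma$ and $\widetilde\Gamma\times\DD$ have no higher cohomology. The exponential sequence then gives
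$$\Pic(\widetilde\Gamma\times\DD)=H^2(\widetilde\Gamma\times\DD,\Z)=H^2(\widetilde\Gamma,\Z)=\Pic(\widetilde\Gamma).$$
The double dual of the pullback of $\cP$ to $\widetilde\Gamma\times\DD$ is a line bundle, so it comes from a line bundle $G$ on $\widetilde\Gamma$. Now $\cP$ and the pullback of $\nu_*G$ to $\Gamma\times\DD$ are reflexive sheaves which agree off $\{0\}\times\DD$, so they are isomorphic. In particular the depth of $\cP$ is constant along $\{0\}\times\DD$. The points of this set with $t_2$ small and non-zero lie over $B^{\rm int}$, where $\cP$ is Cohen--Macaulay by Lemma \ref{integral}. Hence it is Cohen--Macaulay at $(I,M)$.

Finally, $X$ is smooth of dimension $4$ and the fibres of $\Omega\to X$ have dimension $2$. Local coordinates at $x$ therefore form a regular sequence on $\cP$. This gives both flatness and the statement about $\cP_x$.
\end{proof}

We will study the sheaves $\cP_x$ on a special fibre by restricting them to copies of the curve. Let $C_b=F\cup R$, and let $N$ be a line bundle of degree $1$ on $F$ and degree $3$ on $R$. Then $\chi(N^F)=0$ and $\chi(N^R)=1$. For any point $p$, with ideal sheaf $\fm_p$, the subsheaf $N\otimes\fm_p$ has Euler characteristic $2$ and satisfies (\ref{stable}). The ideal of the diagonal in $C_b\times C_b$ thus defines a morphism
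$$a_N:C_b\to Y_b,\qquad p\mapsto N\otimes\fm_p.$$
It maps $F$ into one component of $Y_b$ and $R$ into the other, so $a_N(p_1)$ and $a_N(p_2)$ lie on both. Every invertible $M\in Y_b$ lies in the image of some $a_N$. Indeed we can take $N=M(p)$, where $p$ is a smooth point chosen on $F$ if $\deg(M|_F)=0$ and on $R$ otherwise.

If $x\in X_b$ corresponds to an invertible sheaf $I$ then $\{x\}\times Y_b$ lies in $U$, and $\cP_x$ is a line bundle on $Y_b$. Put $L=I\otimes N\otimes\omega^{-2}$. Applying $\lambda$ to the family of sequences $0\to L\otimes\fm_p\to L\to L|_p\to0$, indexed by $p\in C_b$, we obtain
\begin{equation}\label{abel}
a_N^*\cP_x\cong L^{-1}=I^{-1}\otimes N^{-1}\otimes\omega^2.
\end{equation}

\begin{lemma}\label{special}
Let $C_b$ be special and let $x,x'\in X_b$.
\begin{itemize}
\item[(a)] We have $\Hom(\cP_x,\cP_x)=\C$.
\item[(b)] If $x,x'$ are distinct and both correspond to invertible sheaves, then $\Hom(\cP_x,\cP_{x'})=0$.
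\end{itemize}
\end{lemma}

\begin{proof}
The sheaf $\cP_x$ has rank one on each of the two components of the reduced projective surface $Y_b$. An endomorphism therefore acts generically by a constant on each component. It is determined by these two constants, since $\cP_x$ is maximal Cohen--Macaulay. Choose a node $p_i$ at which the sheaf $x$ is invertible. As we saw above, $\Omega$ is smooth at $(x,a_N(p_i))$, so $\cP_x$ is invertible near $a_N(p_i)$ and the endomorphism is a regular function there. This point lies on both components, so the two constants agree. This proves (a).

For (b) let $x,x'$ correspond to $I,I'$. By (\ref{abel}), a homomorphism $\cP_x\to\cP_{x'}$ pulls back under $a_N$ to a section of $I\otimes I'^{-1}$. This is a non-trivial line bundle of bidegree $(0,0)$, $(1,-1)$ or $(-1,1)$. In the first case the section has a zero, so it vanishes on one component and hence on both. In the other cases it vanishes on the component of negative degree. It then has two zeros on the component of degree one and vanishes there as well. The homomorphism therefore vanishes along every $a_N(C_b)$. These curves cover a dense subset of the reduced surface $Y_b$, so the homomorphism is zero.
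\end{proof}

\subsection{The composite with the adjoint}
The remaining orthogonality relations follow from a count of dimensions, by the method of Bridgeland and Maciocia. We use the intersection theorem in the following form, see \cite[\S5]{BM}. Let $Q$ be a perfect complex on a smooth variety and let $Z$ be an irreducible component of its support. If at some point of $Z$ the derived fibre of $Q$ has cohomology only in degrees $a,\dots,a+s$, then $Z$ has codimension at most $s$.

\begin{theorem}\label{equivalence}
The Fourier--Mukai functor $\Phi:D(X)\to D(Y)$ whose kernel is $\cP$, extended by zero to $X\times Y$, is an equivalence.
\end{theorem}

\begin{proof}
By flatness $\Phi(\cO_x)=\cP_x$. Using the projections from $X\times X\times Y$, form the perfect complex
$$Q=R\,\mathrm{pr}_{12*}R\mathcal Hom(\mathrm{pr}_{13}^*\cP,\mathrm{pr}_{23}^*\cP)$$
and restrict it to the complement of the diagonal in $X\times X$. Its derived fibre at $(x,x')$ computes $\Ext_Y^*(\cP_x,\cP_{x'})$, and so has cohomology only in degrees $0,\dots,4$.

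We claim that $Q$ vanishes off the diagonal. If not, let $Z$ be a component of its support there. Sheaves on different fibres of $Y$ have disjoint supports, so by Lemma \ref{integral} the set $Z$ lies in $X_b\times X_b$ for one of the finitely many special curves $C_b$. Hence $Z$ has codimension at least $4$. By the intersection theorem the codimension is exactly $4$, so $Z$ is dense in a component of $X_b\times X_b$. It therefore contains a pair of distinct invertible sheaves. By Lemma \ref{special}(b) the fibre of $Q$ at that pair has cohomology only in degrees $1,\dots,4$. The intersection theorem now bounds the codimension of $Z$ by $3$. This contradiction proves the claim.

Thus $\Ext^i_Y(\cP_x,\cP_{x'})=0$ unless $x=x'$ and $0\leq i\leq4$. Moreover $\Hom(\cP_x,\cP_x)=\C$ for all $x$, by Lemmas \ref{integral} and \ref{special}(a). These are the conditions of the Bondal--Orlov criterion \cite[Proposition 7.1]{Huy}, so $\Phi$ is fully faithful. By Bridgeland's criterion \cite[Proposition 7.11]{Huy} it is an equivalence provided that $\cP_x\otimes\omega_Y\cong\cP_x$ for all $x$. This holds by Proposition \ref{smooth}(d).
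\end{proof}

\section{The Brauer group of $Y$}\label{brauer}

We now turn to the difference between the two fibrations. The dualising sheaf of $C_b$ is the restriction of $\cO_S(f)$. It has Euler characteristic $1$, and on a special curve it has degree $0$ on $F$. So it is always stable, and it defines a section of $X\to B$.

A sheaf $M\in Y_b$ is stable of larger slope, so $\Hom(M,\omega_{C_b})=0$. By Serre duality $H^1(M)=0$, and therefore $H^0(M)$ has dimension two for every $M\in Y$. The direct images of the local universal sheaves are thus vector bundles of rank two. They are identified on overlaps up to scalars, so their projectivisations glue to an \'etale locally trivial $\PP^1$-bundle
$$\Pi\to Y.$$
Its class $\alpha\in\Br(Y)$ satisfies $2\alpha=0$, and vanishes exactly when $\Pi$ is the projectivisation of a vector bundle. Over $B^{\rm sm}$ the variety $\Pi$ is the relative third symmetric power of $\cC$, and its projection to $Y$ is the Abel map $\Sym^3C_b\to\Pic^3(C_b)$.

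\begin{proposition}\label{alpha}
The class $\alpha$ is non-zero.
\end{proposition}

\begin{proof}
Suppose that $\alpha=0$. Then $\Pi$ carries a line bundle $G$ of degree one on the fibres of $\Pi\to Y$.

Let $b\in B^{\rm sm}$ and let $\xi\in H^2(\Sym^3C_b,\Z)$ be the class of the divisor $p+\Sym^2C_b$. It has degree one on the fibres of the Abel map, so
$$H^2(\Sym^3C_b,\Z)=\Z\xi\oplus H^2(\Pic^3(C_b),\Z)=\Z\xi\oplus\Lambda^2H^1(C_b,\Z).$$
Write the restriction of $c_1(G)$ as $\xi+\eta$. Both this class and $\xi$ are invariant under monodromy, hence so is $\eta$. By Lemma \ref{net}(d) and Schur's lemma the invariants in $\Lambda^2H^1(C_b,\Z)$ have rank one. They contain the theta class $\theta$, which is primitive because $\theta^2=2$. Thus $\eta=m\theta$ for an integer $m$.

Fix a fibre $F_0$ of the ruling of $S$. It cuts a divisor of degree two on each smooth $C_b$, so over $B^{\rm sm}$ we have a morphism
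$$\sigma:\cC\to\Pi,\qquad p\mapsto p+(F_0\cap C_b).$$
On $C_b$ the class $\sigma^*\xi$ has degree $1$, and $\sigma^*\theta$ has degree equal to the genus, which is $2$. Hence $\sigma^*G$ has odd degree $1+2m$ on the fibres of $q$. Since $\cC$ is smooth this line bundle extends to all of $\cC$, contradicting Lemma \ref{net}(c).
\end{proof}

\begin{remark}
The fibration $Y\to B$ has no rational section. Such a section would be defined away from finitely many points of $\PP^2$, and the complement of these points has trivial Brauer group. The section would therefore lift rationally to $\Pi$, giving a divisor of degree three on the generic fibre of $q$. This is the counterpart of the differing sets of fixed points in \cite{NPW}.
\end{remark}

\section{Duality and rationality}\label{end}

\subsection{The proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
The varieties are smooth projective fourfolds by Proposition \ref{smooth}, and (a) is Theorem \ref{equivalence}.

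A general line bundle of degree two on a smooth curve of genus two has a unique effective divisor. So $X$ is birational to the relative symmetric square of $\cC$ over $B^{\rm sm}$. The net defines a finite surjective map $S\to\PP^2$ under which its members are the preimages of lines. Two general points of $S$ therefore lie on exactly one member, and that member is smooth. It follows that $X$ is birational to $\Sym^2S$, and hence to $\Sym^2\C^2$. A general pair $\{(x_1,y_1),(x_2,y_2)\}$ is determined by $x_1+x_2$, $x_1x_2$ and the two coefficients of the line $y=ax+c$ through it. These four functions give a birational map to $\C^4$, which proves (b).

In the same way the part of $\cC\times_B\cC$ over $B^{\rm sm}$ is birational to $S\times S$. It maps to $Y$ by $(p,p')\mapsto\cO(2p+p')$. On each fibre the differential of this map has rank two whenever $p$ and $p'$ have distinct images under the canonical map of $C_b$. So the map is dominant and $Y$ is unirational. By Proposition \ref{alpha} the class $\alpha\in\Br(Y)$ has order two. The Brauer group of a smooth projective stably rational variety is zero \cite{AM}, and this completes (c).
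\end{proof}

\begin{remark}
The dimension of $B$ is constrained from both sides. The proof of (b) needs a member through two general points, so a pencil is too small. On the other hand $\mathbf M_2$ contains strictly semistable sheaves supported on sums of two members of $|h|$. These curves form a closed subset of codimension three in $|H|$, which no linear system larger than a net can avoid.
\end{remark}

\subsection{Other invariants and higher dimensions}

\begin{proof}[Proof of Corollary \ref{cor}]
The varieties $X_n=X\times\PP^{n-4}$ and $Y_n=Y\times\PP^{n-4}$ are unirational. They are derived equivalent by the external product of $\cP$ with the structure sheaf of the diagonal. The first is rational, while $\Br(Y_n)=\Br(Y)\neq0$. For a smooth projective variety each of the following properties implies the next, see \cite{CTP}: rationality, stable rationality, retract rationality, universal triviality of $CH_0$, vanishing of the Brauer group. So $X_n$ has all of them and $Y_n$ has none.

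For $L$-equivalence we use an invariant of Ekedahl \cite{Ek}. To a smooth projective variety $V$ attach the polynomial $\sum_i[H^i(V,\Z)]\,t^i$, with coefficients in the Grothendieck group of finitely generated abelian groups under direct sum. By the blow-up formula and Bittner's presentation \cite{Bit} this extends to an additive map on the Grothendieck ring of varieties. Multiplication by $\LL$ becomes multiplication by $t^2$. Hence $L$-equivalent smooth projective varieties have isomorphic integral cohomology groups in each degree. For a smooth projective unirational variety the Brauer group is the torsion subgroup of $H^3$, so $X_n$ and $Y_n$ are not $L$-equivalent.
\end{proof}

\end{document}
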